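\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb,fullpage}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rank}{rank}
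\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\des}{des}
\newcommand{\In}{\mathsf{in}}
\newcommand{\Out}{\mathsf{out}}

\begin{document}

\title{Log-concavity for $h$-vectors of quiver invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $h$-vector of a standard graded ring lists the coefficients in the numerator of its Hilbert series. For matrix Schubert varieties and their skew-symmetric analogues, Gr\"obner degenerations of Knutson--Miller and Marberg--Pawlowski interpret these numbers through shellings. Shellings do not explain log-concavity, which Stanley proposed as a property of Cohen--Macaulay domains and which is known to fail in that generality.

We prove that the $h$-vector is log-concave for the ring of path invariants of every acyclic quiver, with every dimension vector. As applications, we show that the $h^*$-polynomial of every unit flow polytope is log-concave, and we prove the log-concave form of the Neggers--Stanley conjecture for all labeled strongly planar posets. The same method applies to matrix Schubert varieties, generic Pfaffian rings, and Schubert varieties in spinor varieties. Our main tool is a change of variables in the Riemann--Roch formula that turns the entries of an $h$-vector into mixed Chern numbers of two globally generated bundles.
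\end{abstract}

\tableofcontents

\section{Introduction}

Let $R=\bigoplus_{N\geq 0}R_N$ be a $\CC$-algebra of dimension $D$ that is generated by finitely many elements of degree one. Its \emph{$h$-polynomial} is defined by
\[
\sum_{N\geq 0}\dim (R_N)\, t^N=\frac{h_0+h_1t+h_2t^2+\cdots}{(1-t)^D}.
\]
We call a polynomial $\sum_k h_kt^k$ \emph{log-concave} if its coefficients are nonnegative, have no internal zeros, and satisfy $h_k^2\geq h_{k-1}h_{k+1}$. Such coefficients are unimodal.

A rich supply of graded rings comes from rank conditions. A \emph{matrix Schubert variety} $X_w$ is defined by bounding the ranks of the northwest submatrices of a matrix. A \emph{skew-symmetric matrix Schubert variety} $X^{\mathrm{ss}}_z$ is defined in the same way inside the space of skew-symmetric matrices. Their Hilbert series are governed by the following result.

\begin{thm}[\cite{KM,KMsub,MP}]\label{thm:known}
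For suitable term orders, the prime ideals of $X_w$ and $X^{\mathrm{ss}}_z$ have initial ideals that are Stanley--Reisner ideals of shellable simplicial complexes.
\end{thm}

It follows that each $h_k$ counts certain pipe dreams. This says little about the shape of the sequence $(h_k)$, since a shellable complex need not even have a unimodal $h$-vector. Stanley \cite{Stanley} suggested that $h$-polynomials of Cohen--Macaulay \emph{domains} should be log-concave. There are counterexamples (see \cite{BrentiSurvey}), so the problem is to find the right class of domains. Two well-known candidates are the ladder determinantal rings, proposed by Conca and Herzog \cite{CH}, and the Ehrhart rings of order polytopes.

This paper proves log-concavity for a large class of rings that has both determinantal and toric members. Let $Q$ be a finite quiver with no oriented cycles. Attach a nonzero finite-dimensional vector space $E_v$ to each vertex $v$, and put $\alpha_v=\dim E_v$. A vertex is \emph{inner} if it is neither a source nor a sink. Define
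\[
\Rep(Q,\alpha)=\bigoplus_{v\to w}\Hom(E_v,E_w),\qquad G=\prod_{v\text{ inner}}\GL(E_v),\qquad R(Q,\alpha)=\CC[\Rep(Q,\alpha)]^G.
\]
By the first fundamental theorem of invariant theory, $R(Q,\alpha)$ is generated by the entries of the matrix products along paths from a source to a sink. We give these generators degree one. The ring is a normal domain, and it is Cohen--Macaulay by the Hochster--Roberts theorem.

\begin{thm}[See Theorem~\ref{thm:quiver} and Corollary~\ref{cor:ring}]\label{thm:intro1}
For every acyclic quiver $Q$ and every dimension vector $\alpha$, the $h$-polynomial of $R(Q,\alpha)$ is log-concave.
\end{thm}

The quiver $\bullet\to\bullet\to\bullet$ gives the generic determinantal rings. A path with multiple arrows gives the \emph{tensor train varieties}, which consist of the tensors in $V_1\otimes\cdots\otimes V_n$ whose flattenings $(V_1\otimes \cdots\otimes V_i)^*\to V_{i+1}\otimes\cdots\otimes V_n$ have bounded ranks.

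When every $\alpha_v=1$, we obtain the Ehrhart ring of the \emph{unit flow polytope} of $Q$. This polytope consists of the nonnegative functions on the arrows that are conserved at each inner vertex and have total value one on the arrows leaving the sources.

\begin{thm}[See Corollary~\ref{cor:flow}]\label{thm:intro2}
The unit flow polytope of every acyclic directed graph has a log-concave $h^*$-polynomial.
\end{thm}

Our proof also covers certain modules of semi-invariants, and this has consequences for posets. Let $P$ be a poset with $n$ elements and let $\omega:P\to\{1,\dots,n\}$ be any bijection. Read each linear extension $\pi$ of $P$ as a word in the labels, and set $W_{P,\omega}(t)=\sum_\pi t^{\des(\pi)}$. The Neggers--Stanley conjecture asserted that this polynomial has only real roots. Br\"and\'en \cite{Branden} and Stembridge \cite{Stembridge} disproved this, leaving the question of whether $W_{P,\omega}$ is log-concave.

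Let $\hat P$ be $P$ with a new minimum $\hat 0$ and a new maximum $\hat 1$. One calls $P$ \emph{strongly planar} if the Hasse diagram of $\hat P$ can be drawn with all edges going upward and no crossings.

\begin{thm}[See Theorem~\ref{thm:poset}]\label{thm:intro3}
If $P$ is strongly planar, then $W_{P,\omega}(t)$ is log-concave for every labeling $\omega$.
\end{thm}

Br\"and\'en's counterexamples consist of two chains joined by one relation. They are strongly planar, so the conclusion cannot be improved to real-rootedness.

Finally, we return to minors and Pfaffians.

\begin{thm}[See Theorem~\ref{thm:msv} and Corollaries~\ref{cor:pf} and \ref{cor:spinor}]\label{thm:intro4}
The coordinate rings of the following varieties have log-concave $h$-polynomials:
\begin{itemize}
\item[(a)] all matrix Schubert varieties;
\item[(b)] the varieties of $n\times n$ skew-symmetric matrices of rank at most $2r$;
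\item[(c)] all Schubert varieties in spinor varieties, in the embedding by Pfaffians.
\end{itemize}
\end{thm}

Several special cases and weaker statements were known. Rubey \cite{Rubey} proved log-concavity for ladder determinantal rings defined by $2\times 2$ minors. Unimodality holds for Gorenstein flow polytopes by a theorem of Bruns and R\"omer \cite{BR}, and for naturally labeled graded posets by work of Reiner and Welker \cite{RW}. Both arguments require a symmetric $h$-vector, which we do not assume. Brenti \cite{BrentiMemoir} proved real-rootedness for some planar families, including Ferrers shapes with column-strict labelings.

All of our theorems come from one formula, Theorem~\ref{thm:main}, which has the form
\[
h_k=\int_Y c_k(\cA^*)\,c_{d-k}(\cB^*).
\]
Here $Y$ is a $d$-dimensional tower of Grassmann bundles. The idea of realizing an $h$-vector by intersection numbers and then applying the Khovanskii--Teissier inequalities is due to Huh \cite{Huh}, who used it for representable matroids. Our passage from Euler characteristics to Chern numbers is modeled on the exceptional isomorphisms of Berget, Eur, Spink and Tseng \cite{BEST} for permutohedral varieties. Their two substitutions correspond to the values $t=0$ and $t=\infty$ in \eqref{eq:phi}. The new step is to let the substitution depend on the variable $t$ of the Hilbert series, which makes all signs disappear. Computing Hilbert series on a vector bundle is the method of Kempf, Lascoux and Weyman \cite{Weyman}. The towers that we attach to quivers are Craw's quiver flag varieties \cite{Craw}.

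We do not prove log-concavity for every $X^{\mathrm{ss}}_z$, and we leave this open. The degrees of these $h$-polynomials are studied in \cite{Chou}. The end of Section~\ref{sec:pf} explains where our argument stops.

\section{Preliminaries}

We work over $\CC$. The \emph{roots} of a vector bundle $\cE$ will always mean the Chern roots of the dual bundle $\cE^*$. We write $\mathbb{S}_\mu$ for the Schur functor of a weakly decreasing integer sequence $\mu$.

\subsection{Grassmann bundles}

Let $\cE$ be a bundle of rank $a+b$ on a smooth projective variety, with roots $z_1,\dots,z_{a+b}$. Let $\pi$ be the projection from the Grassmann bundle of rank $a$ subbundles $\cS\subseteq\cE$. Write $x_1,\dots,x_a$ for the roots of $\cS$ and $y_1,\dots,y_b$ for the roots of $\cE/\cS$. The relative tangent bundle $\Hom(\cS,\cE/\cS)$ has Chern roots $x_i-y_j$.

We need two standard facts. First, if $f(x;y)$ is a power series that is symmetric in each set of variables, then
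\begin{equation}\label{eq:gysin}
\pi_*f(x;y)=\sum_{|I|=a}\frac{f(z_I;z_{I^c})}{\prod_{i\in I,\,j\notin I}(z_i-z_j)},
\end{equation}
where $I$ runs over subsets of $\{1,\dots,a+b\}$; see \cite[Ch.~4]{FP}. The right side is a symmetric power series in $z_1,\dots,z_{a+b}$.

The second fact is a case of Bott's theorem \cite[\S4.1]{Weyman}. Suppose $\mu_1\geq\dots\geq\mu_a\geq -b$. Then the higher direct images of $\mathbb{S}_\mu(\cS^*)$ vanish, and
\begin{equation}\label{eq:bott}
\pi_*\mathbb{S}_\mu(\cS^*)=\begin{cases}\mathbb{S}_\mu(\cE^*)&\text{if }\mu_a\geq 0,\\ 0&\text{if }-b\leq \mu_a<0.\end{cases}
\end{equation}

\subsection{Mixed Chern numbers}

The next lemma is a known consequence of the Khovanskii--Teissier inequalities. We recall the argument.

\begin{lem}\label{lem:KT}
Let $\cE$ and $\cF$ be globally generated bundles on an irreducible smooth projective variety $Y$ of dimension $d$. Then $\sum_k t^k\int_Yc_k(\cE)c_{d-k}(\cF)$ is log-concave.
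\end{lem}

\begin{proof}
Choose surjections onto $\cE$ and $\cF$ from trivial bundles, with kernels $\cK$ and $\cK'$ of positive ranks $e+1$ and $f+1$. Let $Z=\PP(\cK)\times_Y\PP(\cK')$, where $\PP$ denotes the bundle of lines. The two hyperplane classes $\xi$ and $\eta$ are nef, because $\cK$ and $\cK'$ are subbundles of trivial bundles. Since $c(\cK)^{-1}=c(\cE)$ and $c(\cK')^{-1}=c(\cF)$, we have
\[
\int_Yc_k(\cE)c_{d-k}(\cF)=s_{e+k},\qquad\text{where } s_i=\int_Z\xi^i\eta^{\dim Z-i}.
\]
For ample classes in place of $\xi$ and $\eta$, the numbers $s_i$ are positive and satisfy $s_i^2\geq s_{i-1}s_{i+1}$ \cite[\S1.6]{Laz}. Hence $s_j^{l-i}\geq s_i^{l-j}s_l^{j-i}$ for $i<j<l$. These inequalities pass to nef classes by continuity. They give both log-concavity and the absence of internal zeros.
\end{proof}

\section{Hilbert series of towers}

In this section we express certain Hilbert series through Chern numbers. Section~\ref{sec:towers} sets up notation, Section~\ref{sec:key} proves an invariance property of integrals, and Section~\ref{sec:formula} derives the formula. We omit pullbacks from the notation.

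\subsection{Towers}\label{sec:towers}

\begin{defn}
A \emph{tower} is a sequence $Y=Y_r\to\dots\to Y_1\to Y_0=\mathrm{pt}$, with a bundle $\cS_v$ on $Y_v$ for each $1\leq v\leq r$, that is built as follows. On $Y_{v-1}$ we are given a bundle $\cV_v$ and a subbundle $\cU_v\subseteq \cV_v$. Each is isomorphic to a (possibly empty) direct sum of copies of $\cO,\cS_1,\dots,\cS_{v-1}$. Then $Y_v$ is the Grassmann bundle of subbundles $\cS_v$ of a fixed rank with
\[
\cU_v\subseteq \cS_v\subseteq \cV_v.
\]
\end{defn}

Put $a_v=\rank(\cS_v/\cU_v)$ and $b_v=\rank(\cV_v/\cS_v)$. The variety $Y$ is smooth, projective and irreducible of dimension $d=\sum_va_vb_v$. By induction each $\cS_v$ is a subbundle of a trivial bundle, so $\cS_v^*$ is globally generated.

Fix a direct sum $\cW$ of copies of $\cO,\cS_1,\dots,\cS_r$. Also fix integers $m_1,\dots,m_r$, and let $\cL=\bigotimes_v(\det\cS_v^*)^{m_v}$. We define two formal integer combinations of $\cO,\cS_1,\dots,\cS_r$ by
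\begin{equation}\label{eq:AB}
\cA=\cW+\sum_va_v(\cV_v-\cS_v)-\sum_vm_v\cS_v,
\qquad
\cB=\sum_vb_v(\cS_v-\cU_v)+\sum_vm_v\cS_v.
\end{equation}

\begin{defn}
The triple $(Y,\cW,\cL)$ is \emph{positive} if every $\cS_v$ has a nonnegative coefficient in both $\cA$ and $\cB$. There is no condition on the coefficient of $\cO$.
\end{defn}

\subsection{The key lemma}\label{sec:key}

We take cohomology with coefficients in the field $\QQ(t)$. Let $\Lambda_v$ be the polynomial ring over $\QQ(t)$ in symbols $p_k^{(w)}$ of degree $k$, for $k\geq 1$ and $1\leq w\leq v$, completed with respect to degree. Thus $\Lambda_0=\QQ(t)$.

A \emph{coordinate} is a power series $\phi\in\QQ(t)[[x]]$ with $\phi(0)=0$ and $\phi'(0)\neq 0$. For a bundle $\cE$ with roots $z_i$, define
\[
p_k^\phi(\cE)=\sum_i\phi(z_i)^k.
\]
This class is additive in exact sequences, vanishes on trivial bundles, and lies in codimension at least $k$. There is therefore a continuous ring homomorphism
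\[
\ev_\phi:\Lambda_v\to H^*(Y_v),\qquad p_k^{(w)}\mapsto p_k^\phi(\cS_w).
\]
Let $x_i$ be the roots of $\cS_v/\cU_v$ and let $y_j$ be the roots of $\cV_v/\cS_v$. Set
\[
J_v^\phi=\prod_{i,j}\frac{x_i-y_j}{\phi(x_i)-\phi(y_j)}\in H^*(Y_v).
\]
Each factor is a power series, since $\phi'(0)\neq 0$.

\begin{lem}\label{lem:key}
For each $F\in\Lambda_r$, the integral $\int_Y\ev_\phi(F)\,J_1^\phi\cdots J_r^\phi$ does not depend on the coordinate $\phi$.
\end{lem}

\begin{proof}
This is clear when $r=0$. Suppose $r>0$ and write $\pi:Y_r\to Y_{r-1}$. By induction and the projection formula, it is enough to find $F'\in\Lambda_{r-1}$, independent of $\phi$, such that
\begin{equation}\label{eq:step}
\pi_*\bigl(\ev_\phi(F)J_r^\phi\bigr)=\ev_\phi(F').
\end{equation}

Let $a=a_r$, $b=b_r$ and $\cE=\cV_r/\cU_r$. The bundles $\cU_r$ and $\cV_r$ are sums of earlier tautological bundles and trivial bundles. So there are integer combinations $u_k$ and $e_k$ of $p_k^{(1)},\dots,p_k^{(r-1)}$ such that
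\[
\ev_\phi(u_k)=p_k^\phi(\cU_r)\quad\text{and}\quad \ev_\phi(e_k)=p_k^\phi(\cE)\qquad\text{for all }\phi.
\]
Introduce indeterminates $\zeta_1,\dots,\zeta_{a+b}$. Let $\tilde F(\zeta_1,\dots,\zeta_a)$ be the series obtained from $F$ by substituting $u_k+\zeta_1^k+\dots+\zeta_a^k$ for each $p_k^{(r)}$. It is symmetric, with coefficients in $\Lambda_{r-1}$. Applying $\ev_\phi$ to these coefficients, we have
\[
\ev_\phi(F)=(\ev_\phi\tilde F)\bigl(\phi(x_1),\dots,\phi(x_a)\bigr).
\]
Next consider
\[
H(\zeta_1,\dots,\zeta_{a+b})=\sum_{|I|=a}\frac{\tilde F(\zeta_I)}{\prod_{i\in I,\,j\notin I}(\zeta_i-\zeta_j)}.
\]
This is a symmetric power series with coefficients in $\Lambda_{r-1}$. Write it as a series in the first $a+b$ power sums of the $\zeta_i$, and replace the $k$th power sum by $e_k$. Call the result $F'$. It does not involve $\phi$.

Let $z_i$ be the roots of $\cE$. When we apply \eqref{eq:gysin}, the numerator of $J_r^\phi$ cancels the denominator in that formula. We get
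\[
\pi_*\bigl(\ev_\phi(F)J_r^\phi\bigr)
=\sum_{|I|=a}\frac{(\ev_\phi\tilde F)(\phi(z_I))}{\prod_{i\in I,\,j\notin I}(\phi(z_i)-\phi(z_j))}
=(\ev_\phi H)\bigl(\phi(z_1),\dots,\phi(z_{a+b})\bigr).
\]
The $k$th power sum of the $\phi(z_i)$ is $\ev_\phi(e_k)$, so the last expression is $\ev_\phi(F')$. This proves \eqref{eq:step}.
\end{proof}

\subsection{Chern numbers for $h$-vectors}\label{sec:formula}

We can now prove our main formula.

\begin{thm}\label{thm:main}
Let $Y$ be a tower of dimension $d$, with $\cW$, $\cL$, $\cA$, $\cB$ as in Section~\ref{sec:towers}. Put $D=d+\rank\cW$. Then
\[
\sum_{N\geq 0}\chi\bigl(Y,\Sym^N(\cW^*)\otimes\cL\bigr)\,t^N=\frac{h(t)}{(1-t)^D},
\qquad\text{where}\quad
h(t)=\sum_{k=0}^dt^k\int_Yc_k(\cA^*)\,c_{d-k}(\cB^*).
\]
If $(Y,\cW,\cL)$ is positive, then $h(t)$ is log-concave.
\end{thm}

\begin{proof}
For a formal combination $\cE=n_0\cO+\sum_vn_v\cS_v$ and for $s\in\{1,t\}$, define
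\[
C_s(\cE)=\exp\Bigl(\sum_{v=1}^r\sum_{k\geq 1}n_v\frac{(-1)^{k-1}s^k}{k}\,p_k^{(v)}\Bigr)\in\Lambda_r.
\]
This is multiplicative in $\cE$. If $\cE$ represents a bundle with roots $z_i$, then $\ev_\phi C_s(\cE)=\prod_i(1+s\phi(z_i))$. We apply Lemma~\ref{lem:key} to $F=C_t(\cA)C_1(\cB)$ with two different coordinates.

For $\phi(x)=x$ we have $J_v^\phi=1$, and the integral in the lemma is $h(t)$.

For the second coordinate, take
\begin{equation}\label{eq:phi}
\phi(x)=\frac{e^x-1}{1-te^x},
\end{equation}
which has $\phi'(0)=1/(1-t)$. Direct calculation gives
\begin{equation}\label{eq:three}
1+t\phi(x)=\frac{1-t}{1-te^x},\qquad
\frac{1+\phi(x)}{1+t\phi(x)}=e^x,\qquad
\frac{(1+\phi(x))(1+t\phi(y))}{\phi(x)-\phi(y)}=\frac{1-t}{1-e^{y-x}}.
\end{equation}
We split $\ev_\phi(F)\prod_vJ_v^\phi$ into factors according to the terms of \eqref{eq:AB}.
\begin{itemize}
\item By the first identity, the term $\cW$ contributes $(1-t)^{\rank\cW}\prod_i(1-te^{w_i})^{-1}$, where the $w_i$ are the roots of $\cW$. The product is $\sum_N\operatorname{ch}(\Sym^N\cW^*)t^N$.
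\item By the second identity, the terms $\mp m_v\cS_v$ together contribute $\operatorname{ch}(\cL)$.
\item By the third identity, the terms $a_v(\cV_v-\cS_v)$ and $b_v(\cS_v-\cU_v)$, together with $J_v^\phi$, contribute
\[
\prod_{i=1}^{a_v}\prod_{j=1}^{b_v}\frac{(1+\phi(x_i))(1+t\phi(y_j))(x_i-y_j)}{\phi(x_i)-\phi(y_j)}
=(1-t)^{a_vb_v}\prod_{i,j}\frac{x_i-y_j}{1-e^{-(x_i-y_j)}}.
\]
The last product is the Todd class of the relative tangent bundle of $Y_v\to Y_{v-1}$.
\end{itemize}
Lemma~\ref{lem:key} therefore gives
\[
h(t)=(1-t)^D\sum_{N\geq 0}t^N\int_Y\operatorname{ch}\bigl(\Sym^N(\cW^*)\otimes\cL\bigr)\operatorname{td}(Y),
\]
where rational functions of $t$ are expanded at $t=0$. The first assertion follows from the Hirzebruch--Riemann--Roch theorem.

If the triple is positive, then $\cA^*$ and $\cB^*$ have the same Chern classes as direct sums of the globally generated bundles $\cS_v^*$. The second assertion follows from Lemma~\ref{lem:KT}.
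\end{proof}

\section{Log-concavity for rings and modules}

Here we prove the theorems in the introduction. In each case the task is to find a positive triple with the required Hilbert series.

\subsection{Quiver invariants}

Let $Q$, $\alpha$ and $G$ be as in the introduction. For each vertex $v$, define
\[
\In_v=\sum_{u\to v}\alpha_u\qquad\text{and}\qquad \Out_v=\sum_{v\to w}\alpha_w,
\]
where the sums are over arrows. Grade $\CC[\Rep(Q,\alpha)]$ by the total degree in the arrows that leave the sources. This induces the stated grading on $R(Q,\alpha)$. Given integers $m=(m_v)$ indexed by the inner vertices, let
\[
M(Q,\alpha,m)=\Bigl(\CC[\Rep(Q,\alpha)]\otimes\bigotimes_{v\text{ inner}}(\det E_v^*)^{m_v}\Bigr)^G.
\]
This is a graded module over $R(Q,\alpha)=M(Q,\alpha,0)$.

Assume for now that $\alpha_v\leq\Out_v$ for all inner $v$. Number the inner vertices $1,\dots,r$ so that each arrow between them points to the smaller number. For a sink $w$, let $\cS_w$ be the trivial bundle with fiber $E_w$. Define a tower $Y$ by
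\[
\cU_v=0,\qquad \cV_v=\bigoplus_{v\to w}\cS_w,\qquad \rank\cS_v=\alpha_v.
\]
Let $\cW=\bigoplus_{s\to w}\Hom(E_s,\cS_w)$, where the sum is over the arrows leaving the sources. As before, let $\cL=\bigotimes_v(\det\cS_v^*)^{m_v}$.

\begin{lem}\label{lem:invariants}
If $m_v\geq\alpha_v-\Out_v$ for all inner $v$, then
$\dim M(Q,\alpha,m)_N=\chi(Y,\Sym^N(\cW^*)\otimes\cL)$ for all $N\geq0$.
\end{lem}

\begin{proof}
Put $V_v=\bigoplus_{v\to w}E_w$. For $0\leq j\leq r$, let
\[
G_j=\prod_{v\leq j}\GL(E_v),\qquad L_j=\bigotimes_{v\leq j}(\det E_v^*)^{m_v},\qquad T_j=\bigotimes_{v\leq j}\Sym(E_v\otimes V_v^*).
\]
Each finite-dimensional representation $P$ of $G_j$ gives a bundle $P(\cS)$ on $Y_j$, on replacing each $E_v$ by $\cS_v$. We claim that if $P$ is a direct sum of tensor products of polynomial Schur functors of $E_1^*,\dots,E_j^*$, then
\begin{equation}\label{eq:claim}
\chi\bigl(Y_j,(P\otimes L_j)(\cS)\bigr)=\dim(P\otimes L_j\otimes T_j)^{G_j}.
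\end{equation}
The lemma is the case $j=r$ and $P=\Sym^N\bigl(\bigoplus_{s\to w}E_s\otimes E_w^*\bigr)$.

The claim is trivial for $j=0$. For $j>0$ we may assume that $P=P'\otimes\mathbb{S}_\lambda(E_j^*)$, where $P'$ is a representation of $G_{j-1}$. Let $\mu$ be obtained by adding $m_j$ to each of the $\alpha_j$ entries of $\lambda$. Its last entry is at least $\alpha_j-\Out_j=-b_j$, so \eqref{eq:bott} applies. On the other side, the Cauchy formula gives
\[
\bigl(\mathbb{S}_\mu(E_j^*)\otimes\Sym(E_j\otimes V_j^*)\bigr)^{\GL(E_j)}=
\begin{cases}\mathbb{S}_\mu(V_j^*)&\text{if $\mu$ is a partition},\\0&\text{otherwise}.\end{cases}
\]
Our numbering ensures that $\GL(E_j)$ acts trivially on $T_{j-1}$. If $\mu$ is not a partition, then both sides of \eqref{eq:claim} vanish. Otherwise they equal the two sides of \eqref{eq:claim} for $j-1$ and the representation $P'\otimes\mathbb{S}_\mu(V_j^*)$. The claim follows by induction.
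\end{proof}

\begin{thm}\label{thm:quiver}
Suppose that for all inner vertices $v$ we have $\alpha_v\leq\Out_v$ and
\[
\alpha_v-\Out_v\leq m_v\leq\In_v-\alpha_v.
\]
Let $D=\dim\Rep(Q,\alpha)-\dim G$. Then $M(Q,\alpha,m)$ has Hilbert series $h(t)/(1-t)^D$, where
\begin{equation}\label{eq:quiver}
h(t)=\int_Y\ \prod_{v\text{ inner}}\ \prod_{x\text{ root of }\cS_v}(1+tx)^{\In_v-\alpha_v-m_v}\,(1+x)^{\Out_v-\alpha_v+m_v}.
\end{equation}
This polynomial is log-concave.
\end{thm}

\begin{proof}
We have $a_v=\alpha_v$ and $b_v=\Out_v-\alpha_v$, so $\dim Y+\rank\cW=D$. For an inner vertex $w$, each arrow $u\to w$ contributes $\alpha_u$ copies of $\cS_w$ to $\cW+\sum_va_v\cV_v$. Hence, up to multiples of $\cO$,
\[
\cA=\sum_v(\In_v-\alpha_v-m_v)\,\cS_v\qquad\text{and}\qquad\cB=\sum_v(\Out_v-\alpha_v+m_v)\,\cS_v.
\]
Our hypotheses say that $(Y,\cW,\cL)$ is positive. Now apply Lemma~\ref{lem:invariants} and Theorem~\ref{thm:main}.
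\end{proof}

\begin{cor}\label{cor:ring}
The $h$-polynomial of $R(Q,\alpha)$ is log-concave for every dimension vector $\alpha$.
\end{cor}

\begin{proof}
Let $v$ be an inner vertex, and put $U=\bigoplus_{u\to v}E_u$ and $V=\bigoplus_{v\to w}E_w$. The ring of $\GL(E_v)$-invariant functions on $\Hom(U,E_v)\times\Hom(E_v,V)$ is the coordinate ring of the variety of maps $U\to V$ of rank at most $\alpha_v$. This variety is all of $\Hom(U,V)$ when $\alpha_v\geq\min(\In_v,\Out_v)$. In that case, lowering $\alpha_v$ to $\min(\In_v,\Out_v)$ does not change the graded ring $R(Q,\alpha)$.

After finitely many such steps we have $\alpha_v\leq\min(\In_v,\Out_v)$ for all inner $v$. Theorem~\ref{thm:quiver} then applies with $m=0$. The resulting polynomial has nonnegative coefficients and constant term $\dim R(Q,\alpha)_0=1$. Thus $h(1)\neq0$, so $h(t)$ is the $h$-polynomial.
\end{proof}

\subsection{Flow polytopes}

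Now take every $\alpha_v=1$, so that $\In_v$ and $\Out_v$ are the indegree and outdegree of $v$. The \emph{value} of a function on the arrows is its sum over the arrows leaving the sources. Its \emph{netflow} at $v$ is its sum over the arrows leaving $v$ minus its sum over the arrows entering $v$.

\begin{cor}\label{cor:flow}
Suppose $-\Out_v<m_v<\In_v$ for all inner $v$. Let $f(N)$ be the number of nonnegative integer functions on the arrows with value $N$ and with netflow $m_v$ at each inner vertex $v$. Let $D$ be the number of arrows minus the number of inner vertices. Then
\[
(1-t)^D\sum_{N\geq0}f(N)t^N
\]
is a log-concave polynomial. In particular, the unit flow polytope of $Q$ has a log-concave $h^*$-polynomial.
\end{cor}

\begin{proof}
The functions being counted are the exponent vectors of the monomials in $M(Q,\alpha,m)_N$, so Theorem~\ref{thm:quiver} applies. The choice $m=0$ is always allowed. In that case $f$ is the Ehrhart polynomial of the unit flow polytope, and the numerator does not vanish at $t=1$.
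\end{proof}

\begin{ex}
The unit flow polytope of $\bullet\rightrightarrows\bullet\rightrightarrows\bullet\rightrightarrows\bullet$ is a cube. Here $Y=\PP^1\times\PP^1$, and the roots of $\cS_1$ and $\cS_2$ are $x_1=\xi$ and $x_2=\xi+\eta$, where $\xi$ and $\eta$ are the hyperplane classes. Formula \eqref{eq:quiver} gives the Eulerian polynomial
\[
\int_Y(1+tx_1)(1+tx_2)(1+x_1)(1+x_2)=\int_Y\Bigl((1+t^2)x_1x_2+t(x_1+x_2)^2\Bigr)=1+4t+t^2.
\]
\end{ex}

\subsection{Planar posets}

Let $(P,\omega)$ be a labeled poset with $n$ elements. Write $\Omega(N)$ for the number of order-preserving maps $g:P\to\{0,1,\dots,N\}$ such that $g(p)<g(q)$ whenever $q$ covers $p$ and $\omega(p)>\omega(q)$. Stanley's theory of $P$-partitions \cite[\S3.15]{EC1} gives
\begin{equation}\label{eq:ppart}
\sum_{N\geq0}\Omega(N)t^N=\frac{W_{P,\omega}(t)}{(1-t)^{n+1}}.
\end{equation}

Suppose $P$ is strongly planar, and fix an upward planar drawing of $\hat P$. We recall the standard duality between such posets and flows; see \cite{MMS}. Each bounded face of the drawing lies between a left chain and a right chain with the same two endpoints. Split the outer face into a left part and a right part. Let $Q$ be the quiver whose vertices are the resulting faces, with one arrow crossing each edge from left to right.

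This quiver is acyclic. Its source and sink are the two outer parts, and its inner vertices are the bounded faces. Given $g:\hat P\to\ZZ$ with $g(\hat0)=0$, put the number $g(q)-g(p)$ on the arrow that crosses the cover relation $p\lessdot q$. This is a bijection onto the integer functions on the arrows with zero netflow at all inner vertices. The value of the image of $g$ is $g(\hat1)$.

\begin{thm}\label{thm:poset}
If $P$ is strongly planar, then $W_{P,\omega}(t)$ is log-concave for every $\omega$.
\end{thm}

\begin{proof}
Extend the labeling by $\omega(\hat0)=0$ and $\omega(\hat1)=n+1$. Define a function $\epsilon$ on the arrows of $Q$ that is $1$ on the arrow crossing $p\lessdot q$ if $\omega(p)>\omega(q)$, and $0$ otherwise. Then $\Omega(N)$ counts the integer functions $\gamma\geq\epsilon$ with value $N$ and zero netflows.

Let $c$ be the value of $\epsilon$. The difference $\gamma-\epsilon$ is nonnegative, has value $N-c$, and has netflow
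\[
m_v=\#\{\text{descents on the left chain of }v\}-\#\{\text{descents on the right chain of }v\}
\]
at each bounded face $v$. The two chains have $\In_v$ and $\Out_v$ edges, so $-\Out_v\leq m_v\leq\In_v$. If either equality held, then $\omega$ would decrease along the whole of one chain and increase along the whole of the other. This is impossible, since the chains have the same endpoints.

Thus Corollary~\ref{cor:flow} applies, and $\sum_N\Omega(N)t^N=t^c\sum_Nf(N)t^N$. Euler's formula gives $D=n+1$. By \eqref{eq:ppart}, the polynomial $W_{P,\omega}(t)$ is $t^c$ times a log-concave polynomial.
\end{proof}

\begin{ex}
Let $P$ consist of a two-element chain labeled $2,1$ from bottom to top, together with an isolated element labeled $3$ drawn to its right. There is one bounded face, with $\In=3$, $\Out=2$ and $m=c=1$. Hence
\[
W_{P,\omega}(t)=t\int_{\PP^1}(1+tx)(1+x)^2=2t+t^2.
\]
This agrees with the linear extensions $213$, $231$ and $321$.
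\end{ex}

\subsection{Matrix Schubert varieties}

For $w\in S_n$, the variety $X_w$ consists of the $n\times n$ matrices whose northwest submatrices have ranks at most those of the permutation matrix of $w$. Every matrix Schubert variety becomes one of these after taking a product with an affine space \cite{Fulton}, and this does not change the $h$-polynomial. The next proof uses towers with $\cU_v\neq0$.

\begin{thm}\label{thm:msv}
The $h$-polynomial of $\CC[X_w]$ is log-concave for every $w\in S_n$.
\end{thm}

\begin{proof}
The invertible matrices are dense in $X_w$, and their column flags form a Schubert variety $\Sigma$ in the flag variety. Every permutation in $S_n$ has a reduced word of the form
\[
(k_1,k_1-1,\dots,1)\,(k_2,k_2-1,\dots,2)\cdots(k_{n-1},\dots,n-1),
\]
where some runs may be empty. Let $Y\to\Sigma$ be the Bott--Samelson resolution for a word of this form. It is built by starting from a constant flag and reading the word from left to right. Each letter $k$ replaces the current subspace of dimension $k$ by a new one, which lies between the current subspaces of dimensions $k-1$ and $k+1$. Thus $Y$ is a tower with all $a_v=b_v=1$.

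Let $\cF_1\subset\dots\subset\cF_n$ be the final flag and let $\cW=\bigoplus_k\cF_k$. Sending a point of the total space of $\cW$ to the matrix with those columns is a proper birational map onto $X_w$. The variety $X_w$ has rational singularities, because up to smooth factors its singularities are those of a Schubert variety \cite{Fulton,Ramanathan}. Hence
\[
\dim\CC[X_w]_N=\chi(Y,\Sym^N\cW^*).
\]

It remains to check that $(Y,\cW,\cO)$ is positive. Let $\cS$ be the bundle created by a letter $k$ in the $j$th run.

The step that creates $\cS$ contributes $-\cS$ to $\cA$, and there is no other negative contribution. If $k>j$, then the next letter is $k-1$, and that step has $\cV=\cS$. If $k=j$, then no later letter equals $k$, so $\cS=\cF_k$ is a summand of $\cW$. In both cases the coefficient of $\cS$ in $\cA$ is nonnegative.

The coefficient of $\cS$ in $\cB$ is $1$ minus the number of letters $k+1$ that are read while $\cS$ is current. A letter $k+1$ is either followed at once by $k$, which replaces $\cS$, or is the last $k+1$ in the word. So this number is at most one.

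Theorem~\ref{thm:main} now gives a log-concave numerator. It has constant term $1$, so it does not vanish at $t=1$ and is the $h$-polynomial.
\end{proof}

\subsection{Pfaffians}\label{sec:pf}

\begin{cor}\label{cor:pf}
The variety of $n\times n$ skew-symmetric matrices of rank at most $2r$ has a log-concave $h$-polynomial.
\end{cor}

\begin{proof}
We may assume that $r\geq1$ and $n\geq 2$. Use coordinates $u_{ij}$ with $i>j$. By Herzog and Trung \cite{HT}, the ideal of this variety has an initial ideal generated by the monomials
\[
u_{i_0j_0}u_{i_1j_1}\cdots u_{i_rj_r}\qquad\text{with}\quad j_0<\dots<j_r<i_r<\dots<i_0.
\]
Let $X$ be the variety of strictly lower triangular $n\times n$ matrices $A$ such that, for each $1\leq c<n$, the block $A_c$ in rows $c+1,\dots,n$ and columns $1,\dots,c$ has rank at most $r$. This is a ladder determinantal variety. The minors of size $r+1$ in the blocks $A_c$ are a Gr\"obner basis for its prime ideal, with antidiagonal initial terms \cite{Narasimhan,HT}. These terms are the monomials above, so the two varieties have the same Hilbert series.

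Let $Q$ have inner vertices $v_1,\dots,v_{n-1}$ of dimension $r$. Give it sources $s_1,\dots,s_{n-1}$ and sinks $t_2,\dots,t_n$ of dimension one, and arrows
\[
s_c\to v_c,\qquad v_c\to t_{c+1},\qquad v_c\to v_{c+1}\ \ (c<n-1).
\]
There is one path from $s_j$ to $t_i$ for each $i>j$, so the path products form a strictly lower triangular matrix $A$. It lies in $X$, because $A_c$ factors through $E_{v_c}$.

Conversely, let $A\in X$. Put the column space of $A_c$ at $v_c$. Let $s_c\to v_c$ pick out the last column of $A_c$, let $v_c\to t_{c+1}$ read the first coordinate, and let $v_c\to v_{c+1}$ delete it. Enlarge each inner space to dimension $r$, extending the maps by zero. The path products of this representation are the entries of $A$.

Hence $\CC[X]\cong R(Q,\alpha)$, and Corollary~\ref{cor:ring} applies.
\end{proof}

The \emph{spinor variety} is the closure of the space of $n\times n$ skew-symmetric matrices $A$ in the projective space with coordinates $\pf(A_{II})$, for all subsets $I$ of even size. Its Schubert varieties are indexed by the strict partitions $\lambda\subseteq(n-1,\dots,2,1)$, where $|\lambda|$ is the dimension.

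\begin{cor}\label{cor:spinor}
The homogeneous coordinate ring of every Schubert variety in the spinor variety has a log-concave $h$-polynomial.
\end{cor}

\begin{proof}
By standard monomial theory \cite{Seshadri}, the degree $N$ part has a basis indexed by the multichains $\mu^1\subseteq\dots\subseteq\mu^N\subseteq\lambda$ of strict partitions. These correspond to the order-preserving maps to $\{0,\dots,N\}$ from the shifted diagram $P=\{(i,j):i\leq j<i+\lambda_i\}$. By \eqref{eq:ppart}, the $h$-polynomial is $W_{P,\omega}$ for an order-preserving labeling $\omega$.

Draw $(i,j)$ at the point $(j-i,i+j)$. This gives an upward planar drawing of $P$. If $P$ is nonempty then it has a unique minimal element, and the vertical ray above each maximal element misses the drawing. So $P$ is strongly planar, and Theorem~\ref{thm:poset} applies.
\end{proof}

For a general variety $X_z^{\mathrm{ss}}$, the natural replacement for $\cW$ is built from exterior squares. Its roots are sums $x+y$ of tautological roots. For the coordinate \eqref{eq:phi} we have
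\[
\frac{1-t}{1-te^{x+y}}=\frac{(1+t\phi(x))(1+t\phi(y))}{1-t\phi(x)\phi(y)}.
\]
The change of variables therefore leaves extra factors $(1-txy)^{-1}$ in the integrand, and Lemma~\ref{lem:KT} does not apply to them.

\section{New proofs of classical results}

Formula \eqref{eq:quiver} also gives a short derivation of the Hilbert series of a generic determinantal ring. This series is classical; see \cite{CH} for a determinantal form.

\begin{thm}
Let $0<r\leq\min(m,n)$. The variety of $m\times n$ matrices of rank at most $r$ has $h$-polynomial
\[
\sum_{\lambda_1\leq r}s_\lambda(1^{m-r})\,s_\lambda(1^{n-r})\,t^{|\lambda|}.
\]
\end{thm}

\begin{proof}
Take the quiver $\bullet\to\bullet\to\bullet$ with dimensions $(n,r,m)$. Then $Y$ is the Grassmannian of $r$-planes in $\CC^m$. By \eqref{eq:quiver} and the dual Cauchy identity,
\[
h(t)=\int_Y\prod_{i=1}^r(1+tx_i)^{n-r}(1+x_i)^{m-r}
=\sum_{\lambda,\mu}t^{|\lambda|}s_\lambda(1^{n-r})\,s_\mu(1^{m-r})\int_Ys_{\lambda'}(x)s_{\mu'}(x).
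\]
The last integral is $1$ if $\lambda$ and $\mu$ are complementary in the rectangle with $m-r$ rows and $r$ columns, and $0$ otherwise. In the first case, the corresponding representations of $\GL_{m-r}$ are dual up to a power of the determinant. Hence $s_\mu(1^{m-r})=s_\lambda(1^{m-r})$.
\end{proof}

When $m=n$, the formula for $h(t)$ is visibly symmetric. The same holds for any quiver with $\alpha_v\leq\In_v=\Out_v$ at every inner vertex, since then $\cA$ and $\cB$ agree up to trivial summands and $h_k=h_{d-k}$. A graded Cohen--Macaulay domain with a symmetric $h$-vector is Gorenstein \cite{StanleyHilbert}. So all such rings $R(Q,\alpha)$ are Gorenstein. This recovers the known cases of square determinantal rings and of flow polytopes with equal indegree and outdegree at each inner vertex.

\end{document}
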